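\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\asdim}{\operatorname{asdim}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbF}{\mathbb{F}}

\begin{document}

\title{Asymptotic Dimension One and Property (T)}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It is shown that an infinite group with Kazhdan's property (T) cannot have asymptotic dimension one. More generally, every infinite Schreier graph of such a group has asymptotic dimension at least two, and this bound is attained. If $X$ is a space of bounded geometry and asymptotic dimension one, then every subgroup of its wobbling group with property (T) is finite.

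These results come from a universal property of Thompson's group $V.$ Every countable group of asymptotic dimension one is locally embeddable into $V,$ and a finitely presented group has an infinite Schreier graph of asymptotic dimension one if and only if it has a homomorphism to $V$ with infinite image. The proofs rest on a Gluing Lemma, which also shows that amenable groups of asymptotic dimension one are locally embeddable into finite groups.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a metric space. Following Gromov~\cite{Gr}, one writes $\asdim X \leq n$ if, for every $r > 0,$ the space is covered by $n+1$ families of sets of uniformly bounded diameter, in such a way that distinct members of the same family are at distance greater than $r.$ The asymptotic dimension of a countable group is computed in any proper left invariant metric, and it is zero precisely for the locally finite groups (see~\cite{DS}).

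A finitely presented group of asymptotic dimension one is virtually free. This was proved by Fujiwara and Whyte~\cite{FW}, by Gentimis~\cite{Ge}, and by Januszkiewicz and \'{S}wi\c{a}tkowski~\cite{JS}. Gentimis observed that finite generation is not enough, since the lamplighter group $\bbZ/2 \wr \bbZ$ has asymptotic dimension one. By a theorem of Dranishnikov and Smith~\cite{DS}, an extension with locally finite kernel never raises the dimension. It follows that a group of asymptotic dimension one may even fail to have the Haagerup property (Example~\ref{relative}).

This leaves the question of whether such a group can have property (T) and be infinite. As far as we know, it has not been decided. Shalom~\cite{Sh} proved that a group with property (T) is a quotient of a finitely presented one, but a bound on the dimension of the quotient gives no bound for the finitely presented group. We answer the question in the negative. \bigskip

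\noindent{\bf Corollary~\ref{groups}.} {\it If $G$ has property {\rm (T)}, then every infinite Schreier graph of $G$ has asymptotic dimension at least two. In particular, if $G$ is infinite, then $\asdim G \geq 2.$} \bigskip

The bound is attained by cocompact lattices in $\SL_3(\mathbb{Q}_p)$ (Example~\ref{sharp}).

The {\em wobbling group} $W(X)$ consists of the permutations of $X$ that move points by a bounded distance. Juschenko and de la Salle~\cite{JdS} took up the problem of how the geometry of $X$ restricts the subgroups of $W(X)$ with property (T). They proved that these subgroups are finite if $X$ has uniformly subexponential growth. They also gave an example, due to Tessera, of a solvable group whose wobbling group contains $\SL_3(\bbZ).$ The following obstruction does not depend on growth. It applies, for instance, to $\bbZ/2 \wr \bbZ$ and to $\bbZ/2 \wr F_2.$ \bigskip

\noindent{\bf Corollary~\ref{wobbling}.} {\it If $X$ has bounded geometry and $\asdim X \leq 1,$ then every subgroup of $W(X)$ with property {\rm (T)} is finite.} \bigskip

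Both statements concern {\em one-dimensional actions} (Definition~\ref{one-dim}). The asymptotic dimension of orbits was used as an obstruction to embeddings of groups by Matte Bon~\cite{MB}. A basic example of a one-dimensional action is that of Thompson's group $V$ on the vertices of a trivalent tree. It turns out that this example accounts for all the others, as long as only finitely many relations are considered at a time. Recall that $G$ is {\em locally embeddable} into a class of groups if every finite subset $E \subseteq G$ admits an injective map $\varphi$ to a group of the class with $\varphi(gh) = \varphi(g)\varphi(h)$ whenever $g,h,gh \in E.$ \bigskip

\noindent{\bf Theorem~\ref{local}.} {\it A group with a faithful one-dimensional action is locally embeddable into $V.$ In particular, this holds for every countable group $G$ with $\asdim G \leq 1.$} \bigskip

\noindent{\bf Theorem~\ref{fp}.} {\it The following are equivalent for a finitely presented group $\Gamma$:
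\begin{enumerate}
\item $\Gamma$ has a one-dimensional action that does not factor through a finite group;
\item $\Gamma$ has a homomorphism to $V$ with infinite image;
\item $\Gamma$ has an infinite Schreier graph of asymptotic dimension one.
\end{enumerate}} \medskip

The results on property (T) follow from Theorem~\ref{fp}, together with Shalom's theorem and Farley's theorem~\cite{Fa} that $V$ has the Haagerup property.

As in the finitely presented case~\cite{FW, Ge, JS}, we cut the space into bounded pieces whose nerve is a graph. Without simple connectivity there is no reason for this graph to be a tree. We therefore discard the nerve, and keep only the finitely many ways in which two pieces can meet. The Gluing Lemma (Lemma~\ref{gluing}) asserts that any consistent way of reassembling the pieces respects the short relations. One such assembly is governed by a stack, in the manner of the context-free graphs of Muller and Schupp~\cite{MS}, and this produces elements of $V.$ In the presence of an invariant mean there is also a finite assembly, which leads to the following. \bigskip

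\noindent{\bf Corollary~\ref{amenable}.} {\it Let $A$ be a countable amenable group with $\asdim A \leq 1.$ Then $A$ is locally embeddable into finite groups, and so is the topological full group of every free minimal action of $A$ on the Cantor set.} \bigskip

For $A = \bbZ,$ the second assertion is a theorem of Grigorchuk and Medynets~\cite{GM}.

\section{Preliminaries}

Groups are discrete unless stated otherwise, and they act on the right. A {\em symmetric} subset of a group is one that contains $1$ and is closed under inverses. A metric space has {\em bounded geometry} if, for every $r,$ the balls of radius $r$ have uniformly bounded cardinality. A {\em Schreier graph} of a finitely generated group is the graph of a transitive action with respect to a finite generating set, equipped with its path metric.

Let $G$ act on a set $X,$ and let $S \subseteq G$ be finite and symmetric. Join $x$ to $xs$ for every $x \in X$ and $s \in S.$ If the points of $X$ are colored with two colors, then the {\em $S$-pieces} of the coloring are the connected components of the subgraphs induced on the two color classes.

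\begin{definition} \label{one-dim}
An action of $G$ on $X$ is {\em one-dimensional} if, for every finite symmetric $S \subseteq G,$ there is a coloring of $X$ with two colors whose $S$-pieces are finite and of bounded cardinality.
\end{definition}

This property is preserved when the action is restricted to an invariant subset, or pulled back along a homomorphism.

\begin{proposition} \label{metric}
If $X$ has bounded geometry and $\asdim X \leq 1,$ then the action of $W(X)$ on $X$ is one-dimensional. A transitive action of a finitely generated group is one-dimensional if and only if its Schreier graph has asymptotic dimension at most one.
\end{proposition}

\begin{proof}
Given $S \subseteq W(X),$ choose $r$ so that the elements of $S$ move points by at most $r,$ and take two families as in the definition of asymptotic dimension. Give the first color to the points covered by the first family, and the second color to the others. Every $S$-piece lies in a single member of one of the families, so bounded geometry bounds its cardinality.

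A finitely generated group acts on its Schreier graph by elements of the wobbling group, which gives one direction of the second statement. For the other, let $S$ be the ball of integer radius $r$ in the group, and take a coloring whose $S$-pieces have at most $N$ points. The pieces have diameter at most $rN,$ and distinct pieces of the same color are at distance greater than $r.$
\end{proof}

The right translations of a countable group $G$ belong to $W(G).$ So if $\asdim G \leq 1,$ then the action of $G$ on itself is one-dimensional.

Let $C = \{0,1\}^{\mathbb{N}}.$ A {\em complete prefix code} is a finite family of binary words $c_1, \ldots, c_m$ such that every element of $C$ is of the form $c_kz$ for exactly one $k.$ Such codes exist for every $m \geq 1;$ for $m=1$ one takes the empty word. {\em Thompson's group} $V$ consists of the permutations of $C$ of the form $c_kz \mapsto d_kz,$ where $(c_k)$ and $(d_k)$ are complete prefix codes of the same size (see~\cite{CFP}).

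\begin{example} \label{V}
Call $z \in C$ {\em aperiodic} if it is not eventually periodic, and join every aperiodic $z$ to $0z$ and $1z.$ Each component $T$ of the resulting graph is a trivalent tree, and so has asymptotic dimension one. The group $V$ preserves $T$ and acts on it by elements of $W(T).$ This action is one-dimensional, by Proposition~\ref{metric}, and it is faithful, because $T$ is dense in $C.$
\end{example}

To a finite symmetric subset $S$ of $G$ we associate the finitely presented group
$$\Gamma_S = \langle \, [s], \; s \in S \; \mid \; [s][t] = [st] \mbox{ whenever } s,t,st \in S \, \rangle.$$
The relations imply that $[1] = 1$ and $[s^{-1}] = [s]^{-1}.$

\begin{lemma} \label{cover}
If $\Gamma$ is finitely presented and $\pi : \Gamma \to G$ is an epimorphism, then there is a finite symmetric generating set $S$ of $G$ for which $\Gamma_S$ is a quotient of $\Gamma.$
\end{lemma}

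\begin{proof}
Take a finite presentation of $\Gamma$ whose relators have length at most $\ell,$ where $\ell \geq 1.$ Let $S$ consist of the elements $\pi(w),$ where $w$ is a word of length at most $\ell$ in the generators and their inverses. Send each generator $a$ to $[\pi(a)].$ By induction on the length, every word $w$ of length at most $\ell$ is sent to $[\pi(w)].$ The relators are therefore sent to $1,$ and the resulting homomorphism $\Gamma \to \Gamma_S$ is onto.
\end{proof}

\section{The Gluing Lemma}

Fix an action of $G$ on $X,$ a finite symmetric set $S \subseteq G,$ and a coloring whose $S$-pieces, called simply {\em pieces,} have at most $N$ points. Enumerate the points of every piece $P$ as $P(1), \ldots, P(|P|).$ Two distinct pieces $P$ and $Q$ are {\em neighbors} if $Ps$ meets $Q$ for some $s \in S.$ Neighbors have different colors, and a piece has at most $N|S|$ neighbors.

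The {\em type} $\tau(P,Q)$ of an ordered pair of neighbors records the color of $P,$ the numbers $|P|$ and $|Q|,$ and, for each of the four equations
$$P(i)s = P(j), \quad P(i)s = Q(j), \quad Q(i)s = P(j), \quad Q(i)s = Q(j),$$
the set of triples $(i,s,j),$ $s \in S,$ for which it holds. There are only finitely many types. The type $\tau = \tau(P,Q)$ determines the {\em opposite} type $\bar{\tau} = \tau(Q,P),$ and $\bar{\tau} \neq \tau$ because of the colors. Let
$$\Theta(P) = \{ \tau(P,Q) \; \mid \; Q \mbox{ is a neighbor of } P \}.$$
Distinct neighbors of $P$ give distinct elements of $\Theta(P).$ Indeed, $\tau(P,Q)$ determines the set of pairs $(i,s)$ with $P(i)s \in Q,$ and these sets are nonempty and pairwise disjoint.

In the next definition, multiple edges are allowed, and every oriented edge $e$ comes with a reverse edge $\bar{e}.$

\begin{definition}
A {\em gluing graph} is a graph $\Lambda,$ together with a piece $P_v$ for every vertex $v$ and a type $\tau(e)$ for every oriented edge $e,$ such that
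\begin{enumerate}
\item $\tau(\bar{e})$ is the opposite of $\tau(e)$;
\item for every vertex $v,$ the map $e \mapsto \tau(e)$ is a bijection from the edges that start at $v$ onto $\Theta(P_v).$
\end{enumerate}
\end{definition}

The two ends of an edge carry pieces of different colors, and so are distinct. Put
$$Y(\Lambda) = \{ (v,i) \; \mid \; v \mbox{ is a vertex of } \Lambda, \; 1 \leq i \leq |P_v| \}.$$
For $s \in S,$ define $(v,i) \cdot s$ as follows. If $P_v(i)s = P_v(j),$ then $(v,i) \cdot s = (v,j).$ Otherwise, $P_v(i)s = Q(j)$ for a neighbor $Q$ of $P_v.$ In that case $(v,i) \cdot s = (w,j),$ where $w$ is the end of the edge $e$ of type $\tau(P_v,Q)$ that starts at $v.$ This makes sense because $\tau(Q,P_v) = \tau(\bar{e}) \in \Theta(P_w),$ so that $|P_w| = |Q|.$

\begin{lemma} \label{gluing} {\rm (The Gluing Lemma)}
If $\Lambda$ is a gluing graph, then the rule $y[s] = y \cdot s$ defines an action of $\Gamma_S$ on $Y(\Lambda).$ The generator $[s]$ fixes $(v,i)$ if and only if $s$ fixes $P_v(i).$ Two points $(v,i)$ and $(w,j)$ lie in the same orbit if and only if $v$ and $w$ lie in the same component of $\Lambda.$
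\end{lemma}

\begin{proof}
Let $e$ be an edge from $v$ to $w,$ of type $\tau(P_v,Q).$ Define $\iota_e : P_v \cup Q \to Y(\Lambda)$ by $P_v(i) \mapsto (v,i)$ and $Q(j) \mapsto (w,j).$ We claim that
\begin{equation} \label{chart}
\iota_e(x) \cdot s = \iota_e(xs) \quad \mbox{whenever } s \in S \mbox{ and } x, xs \in P_v \cup Q.
\end{equation}
For $x \in P_v$ this is the definition, so suppose that $x = Q(j).$ There is a neighbor $Q'$ of $P_w$ with
$$\tau(P_w,Q') = \tau(\bar{e}) = \tau(Q,P_v).$$
If $Q(j)s = Q(k),$ then the equality of types gives $P_w(j)s = P_w(k),$ and so $(w,j) \cdot s = (w,k).$ If $Q(j)s = P_v(i),$ then it gives $P_w(j)s = Q'(i).$ The edge of type $\tau(P_w,Q')$ that starts at $w$ is $\bar{e},$ which ends at $v,$ and so $(w,j) \cdot s = (v,i).$ This proves~(\ref{chart}).

Now let $s,t,st \in S$ and $x = P_v(i).$ Any two of the points $x,$ $xs,$ $xst$ differ by an element of $S,$ so two of them with the same color lie in the same piece. As there are only two colors, either all three points lie in $P_v,$ or all three lie in $P_v \cup Q$ for a single neighbor $Q.$ The definition in the first case, and~(\ref{chart}) in the second, yield
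$$((v,i) \cdot s) \cdot t = (v,i) \cdot st.$$
Since $1$ acts as the identity, each $s \in S$ acts as a permutation, with inverse given by $s^{-1}.$ We thus have an action of $\Gamma_S.$

The statement about fixed points holds because the ends of an edge are distinct. For the last statement, note that the points over a vertex $v$ lie in one orbit, since $P_v$ is connected. For every edge from $v$ to $w,$ some generator takes a point over $v$ to a point over $w.$ Conversely, the generators move points only within the fiber over a vertex or along an edge.
\end{proof}

\section{Thompson's Group}

We keep the notation of the previous section, and construct a gluing graph whose vertex set is a finite union of Cantor sets. The construction depends on two choices:
\begin{itemize}
\item a nonempty finite set of pieces, called {\em roots};
\item for every type $\tau,$ a piece $P_{\tau}$ with $\bar{\tau} \in \Theta(P_{\tau}).$
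\end{itemize}
The second choice is possible, for if $\tau = \tau(P,Q),$ then $Q$ will do.

A {\em state} is a root or a type. If $q$ is a root, put $P_q = q,$ so that every state carries a piece. Draw an arrow $q \to \tau$ from a root $q$ to every $\tau \in \Theta(P_q),$ and from a type $q$ to every $\tau \in \Theta(P_q)$ other than $\bar{q}.$ Then delete the states that cannot be reached from a root by a directed path. What remains is a finite directed graph, which we call the {\em state graph.} No arrow ends at a root, and at least one arrow ends at every remaining type.

\begin{proposition} \label{stack}
There is a homomorphism $\varphi : \Gamma_S \to V$ with the following properties:
\begin{enumerate}
\item if $s \in S$ moves a point of some root, then $\varphi([s]) \neq 1$;
\item if the state graph contains a directed cycle, then $\varphi(\Gamma_S)$ has an infinite orbit of aperiodic sequences.
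\end{enumerate}
\end{proposition}

\begin{proof}
For every type $\tau$ in the state graph, choose a complete prefix code $(c_{q\tau})$ indexed by the arrows $q \to \tau$ that end at $\tau.$ The vertices of $\Lambda$ are the pairs $(q,z),$ where $q$ is a vertex of the state graph and $z \in C.$ The piece at $(q,z)$ is $P_q.$ For every arrow $q \to \tau$ and every $z \in C,$ there is a {\em forward} edge
$$(q,z) \longrightarrow (\tau, c_{q\tau}z)$$
of type $\tau,$ together with its reverse, of type $\bar{\tau}.$

No forward edge ends at $(q,z)$ if $q$ is a root. Exactly one ends there if $q$ is a type, because the code is complete, and its reverse has type $\bar{q}.$ The forward edges that start at $(q,z)$ account once for each of the other elements of $\Theta(P_q).$ So $\Lambda$ is a gluing graph, and $\Gamma_S$ acts on $Y(\Lambda)$ by the Gluing Lemma.

The set $Y(\Lambda)$ is a finite union of copies of $C,$ indexed by the pairs $(q,i)$ with $1 \leq i \leq |P_q|.$ On each copy, a generator $[s]$ does one of three things, according as it stays over the same vertex, follows a forward edge, or follows a reverse edge. It maps the copy to a copy by $z \mapsto z,$ or into a copy by $z \mapsto c_{q\tau}z,$ or it maps each of the finitely many subsets $c_{q'q}C$ to a copy by $c_{q'q}z \mapsto z.$ Choose a complete prefix code $(d_{q,i})$ and identify $Y(\Lambda)$ with $C$ by
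$$((q,z),i) \mapsto d_{q,i}z.$$
Every generator becomes a permutation of $C$ given by finitely many prefix replacements, that is, an element of $V.$ This defines $\varphi,$ and (1) follows from the statement about fixed points in the Gluing Lemma.

If the state graph contains a directed cycle, then it contains an infinite directed path that starts at a root $q.$ Take $z$ aperiodic, and lift this path to a path of forward edges that starts at $(q,z).$ No forward edge ends at the first vertex of the lift, and only one ends at any other, so the vertices of the lift are pairwise distinct. The component of $(q,z)$ is therefore infinite, and so is the orbit of $d_{q,1}z.$
\end{proof}

\begin{theorem} \label{local}
A group with a faithful one-dimensional action is locally embeddable into $V.$ In particular, this holds for every countable group $G$ with $\asdim G \leq 1.$
\end{theorem}

\begin{proof}
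Let $E$ be a finite subset of the group, which we may assume to have at least two elements. Let $S$ be a finite symmetric set that contains $E$ and $EE^{-1},$ and choose a coloring with bounded $S$-pieces. For every $s \in S$ other than $1,$ take as a root some piece that contains a point moved by $s.$ Let $\varphi$ be given by Proposition~\ref{stack}. The map $g \mapsto \varphi([g])$ preserves the products that are defined within $E.$ If $g,h \in E$ are distinct, then
$$\varphi([g])\varphi([h])^{-1} = \varphi([gh^{-1}]) \neq 1,$$
so the map is injective.
\end{proof}

To obtain an infinite image, one has to choose the pieces $P_{\tau}$ more carefully.

\begin{theorem} \label{fp}
The following are equivalent for a finitely presented group $\Gamma$:
\begin{enumerate}
\item $\Gamma$ has a one-dimensional action that does not factor through a finite group;
\item $\Gamma$ has a homomorphism to $V$ with infinite image;
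\item $\Gamma$ has an infinite Schreier graph of asymptotic dimension one.
\end{enumerate}
\end{theorem}

\begin{proof}
The implication (2) $\Rightarrow$ (1) follows from Example~\ref{V}, and (3) $\Rightarrow$ (1) from Proposition~\ref{metric}. Suppose then that $\Gamma$ has a one-dimensional action on $X$ whose image $G$ in the symmetric group of $X$ is infinite. By Lemma~\ref{cover}, there is a finite symmetric generating set $S$ of $G$ and an epimorphism $\Gamma \to \Gamma_S.$ Choose a coloring with bounded $S$-pieces.

A finitely generated group has only finitely many subgroups of a given finite index, so there is no finite bound on the cardinalities of the orbits of $G.$ Consider the graph whose vertices are the pieces and whose edges join neighbors. It has bounded degree, and its components correspond to the orbits. Hence it contains arbitrarily long paths $Q_0, Q_1, \ldots$ without repeated vertices. Put $\tau_j = \tau(Q_{j-1},Q_j).$ On a long enough path some type occurs twice. Passing to a shortest segment on which this happens, we may assume that
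$$\tau_1, \ldots, \tau_k \mbox{ are distinct} \quad \mbox{and} \quad \tau_{k+1} = \tau_1.$$

Take $Q_0$ as the only root, and put $P_{\tau_j} = Q_j$ for $1 \leq j \leq k.$ This is allowed, because these types are distinct and $\bar{\tau}_j = \tau(Q_j,Q_{j-1}) \in \Theta(Q_j).$ Choose the other pieces $P_{\tau}$ arbitrarily. For $1 \leq j \leq k,$ the type $\tau_{j+1} = \tau(Q_j,Q_{j+1})$ belongs to $\Theta(Q_j).$ It differs from $\bar{\tau}_j,$ because $Q_{j+1}$ and $Q_{j-1}$ are distinct neighbors of $Q_j.$ The state graph therefore contains the arrows
$$Q_0 \to \tau_1 \to \tau_2 \to \cdots \to \tau_k \to \tau_1.$$
By Proposition~\ref{stack}, the composition $\Gamma \to \Gamma_S \to V$ has an infinite orbit of aperiodic sequences, which proves (2). This orbit lies in one of the trees of Example~\ref{V}, so the action of $\Gamma$ on it is one-dimensional. Its Schreier graph has asymptotic dimension at most one, by Proposition~\ref{metric}. The dimension is not zero, because the graph is infinite, connected and locally finite. This proves (3).
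\end{proof}

\begin{corollary}
An infinite finitely presented simple group has a nontrivial one-dimensional action if and only if it embeds in $V.$
\end{corollary}

\section{Property (T)}

We refer to~\cite{BHV} for property (T), and use the following two results. The first is due to Shalom~\cite[Thm 6.7]{Sh}: every discrete group with property (T) is a quotient of a finitely presented group with property (T). The second is due to Farley~\cite{Fa}: the group $V$ has a metrically proper action by affine isometries on a Hilbert space. A group with property (T) has a fixed point in every affine isometric action on a Hilbert space, so every subgroup of $V$ with property (T) is finite.

\begin{theorem} \label{kazhdan}
Every one-dimensional action of a group with property {\rm (T)} factors through a finite group.
\end{theorem}

\begin{proof}
Suppose that $G$ has property (T) and a one-dimensional action with infinite image. Pull this action back to a finitely presented group $\Gamma$ with property (T) that maps onto $G.$ By Theorem~\ref{fp}, there is a homomorphism $\Gamma \to V$ with infinite image. This image is a quotient of $\Gamma,$ and so has property (T), contrary to Farley's theorem.
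\end{proof}

A group with property (T) is finitely generated, and its Cayley graph is one of its Schreier graphs. Theorem~\ref{kazhdan} and Proposition~\ref{metric} therefore give the two results stated at the outset.

\begin{corollary} \label{groups}
If $G$ has property {\rm (T)}, then every infinite Schreier graph of $G$ has asymptotic dimension at least two. In particular, if $G$ is infinite, then $\asdim G \geq 2.$
\end{corollary}

\begin{corollary} \label{wobbling}
If $X$ has bounded geometry and $\asdim X \leq 1,$ then every subgroup of $W(X)$ with property {\rm (T)} is finite.
\end{corollary}

Two standard examples mark the limits of Corollary~\ref{groups}.

\begin{example} \label{sharp}
A cocompact lattice in $\SL_3(\mathbb{Q}_p)$ is infinite and has property (T)~\cite{BHV}. It is quasi-isometric to a Euclidean building of dimension two, which has asymptotic dimension two by the work of Lang and Schlichenmaier~\cite{LS}. So the bound cannot be raised.
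\end{example}

\begin{example} \label{relative}
Let $K = \bbF_p((t^{-1}))$ and $G = \bbF_p[t]^2 \rtimes \SL_2(\bbF_p[t]).$ The group $\SL_2(\bbF_p[t])$ acts properly on the locally finite tree of $\SL_2(K),$ and $\bbF_p[t]^2$ is locally finite. The asymptotic dimension of an extension of countable groups is at most the sum of those of the kernel and the quotient~\cite{DS}, so that $\asdim G \leq 1.$ On the other hand, $G$ is a lattice in $K^2 \rtimes \SL_2(K),$ which has property (T) relative to the noncompact subgroup $K^2$~\cite[\S 1.4]{BHV}. The Haagerup property passes from a lattice to the ambient group~\cite[\S 6.1]{CCJJV}, so $G$ does not have it. Thus asymptotic dimension one does not imply the Haagerup property, and the local embeddings of Theorem~\ref{local} cannot in general be replaced by an embedding.
\end{example}

\section{Invariant Means}

An {\em invariant mean} on a $G$-set $X$ is a finitely additive $G$-invariant probability measure defined on all subsets of $X.$ Such a mean allows us to build a finite gluing graph. The device of passing from an invariant measure to an integer solution of a system of matching equations is a familiar one; it was used for free groups by Bowen~\cite{Bo}.

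\begin{theorem} \label{mean}
Suppose that $G$ has a one-dimensional action on $X$ with an invariant mean $\mu,$ and that every $g \neq 1$ moves a set of points of positive mean. Then $G$ is locally embeddable into finite groups.
\end{theorem}

\begin{proof}
Let $S \subseteq G$ be finite and symmetric. As in the proof of Theorem~\ref{local}, it is enough to find an action of $\Gamma_S$ on a finite set in which $[s]$ acts nontrivially for every $s \in S$ other than $1.$ Choose a coloring with bounded $S$-pieces, and enumerate the points of each piece as before. The {\em shape} of a piece $P$ consists of its cardinality, the set of triples $(i,s,j)$ with $P(i)s = P(j),$ and the set $\Theta(P).$ There are finitely many shapes $\sigma,$ and we write $\Theta(\sigma)$ for the last of these data. Put
$$m_{\sigma} = \mu \{ P(1) \; \mid \; P \mbox{ has shape } \sigma \}.$$
Pieces are connected, so there are elements $g_{\sigma,i} \in G$ with $P(i) = P(1)g_{\sigma,i}$ for every piece $P$ of shape $\sigma.$ In particular, if $m_{\sigma} = 0,$ then the union of the pieces of shape $\sigma$ has mean zero.

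The union of two neighbors is also connected. So for every type $\tau$ there is an element $g_{\tau} \in G$ such that $P(1)g_{\tau} = Q(1)$ whenever $\tau(P,Q) = \tau.$ It maps $\{ P(1) \mid \tau \in \Theta(P) \}$ onto $\{ Q(1) \mid \bar{\tau} \in \Theta(Q) \}.$ The invariance of $\mu$ gives
\begin{equation} \label{matching}
\sum_{\sigma \,:\, \tau \in \Theta(\sigma)} m_{\sigma} \; = \sum_{\sigma \,:\, \bar{\tau} \in \Theta(\sigma)} m_{\sigma} \qquad \mbox{for every type } \tau.
\end{equation}
This is a finite homogeneous linear system with integer coefficients. Among its real solutions that vanish wherever $(m_{\sigma})$ does, the rational ones are dense. Hence~(\ref{matching}) has a solution $(n_{\sigma})$ in nonnegative integers with $n_{\sigma} > 0$ exactly when $m_{\sigma} > 0.$

For every shape $\sigma,$ take $n_{\sigma}$ vertices and attach to each a piece of that shape. For every pair $\{\tau, \bar{\tau}\},$ there are as many vertices $v$ with $\tau \in \Theta(P_v)$ as there are vertices $w$ with $\bar{\tau} \in \Theta(P_w).$ Match them, and join each matched pair by an edge of type $\tau$ from $v$ to $w.$ The result is a finite gluing graph $\Lambda,$ and $\Gamma_S$ acts on the finite set $Y(\Lambda).$

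If $s \in S$ is not $1,$ then it moves a set of positive mean, and therefore a point of a piece whose shape $\sigma$ has $m_{\sigma} > 0.$ It then moves the corresponding point of every piece of that shape. Since $n_{\sigma} > 0,$ the Gluing Lemma shows that $[s]$ acts nontrivially on $Y(\Lambda).$
\end{proof}

The {\em topological full group} of an action of $A$ on the Cantor set consists of the homeomorphisms that agree, in a neighborhood of each point, with an element of $A.$

\begin{corollary} \label{amenable}
Let $A$ be a countable amenable group with $\asdim A \leq 1.$ Then $A$ is locally embeddable into finite groups, and so is the topological full group of every free minimal action of $A$ on the Cantor set.
\end{corollary}

\begin{proof}
Let $\mu$ be a right invariant mean on $A.$ The first assertion is Theorem~\ref{mean} for the action of $A$ on itself. For the second, identify $A$ with an orbit $xA$ in the Cantor set. By compactness, an element $g$ of the full group acts on $A$ by right translations on the parts of a finite partition. It therefore belongs to $W(A)$ and preserves $\mu,$ and the action of the full group on $A$ is one-dimensional by Proposition~\ref{metric}. If $g \neq 1,$ then it moves every point of some nonempty open set $U.$ By minimality and compactness, finitely many translates of $U$ cover the Cantor set. So finitely many right translates of $\{ a \in A \mid xa \in U \}$ cover $A,$ and this set has positive mean. Theorem~\ref{mean} applies.
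\end{proof}

We do not know whether the first assertion of Corollary~\ref{amenable} holds without amenability. Nor do we know whether a nonamenable group of asymptotic dimension one must contain a free group of rank two.

\end{document}
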